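\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sma}{\wedge}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\map}{map}
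\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\infl}{inf}
\DeclareMathOperator*{\holim}{holim}

\title{Picard groups and spherical fibrations over classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the stable spherical fibrations over the classifying space of a compact Lie group $G$, or equivalently the homotopy coherent actions of $G$ on the sphere spectrum, and show that all of them come from stable vector bundles. This determines the Picard group of Borel $G$-spectra, and we use it to find the Picard group of cyclotomic spectra.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we determine all the ways in which a compact Lie group $G$ can act, up to coherent homotopy, on the sphere spectrum. The main tool is a $p$-adic dimension function, which lets us recognize such an action from its restrictions to cyclic subgroups.

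Let $F=GL_1(S^0)$ be the monoid of stable self-equivalences of spheres. The group $[BG,BF]$ classifies both stable spherical fibrations over $BG$ and coherent actions of $G$ on $S^0$, so
\[
 \Pic(\Fun(BG,Sp)) \cong \bZ \times [BG,BF].
\]
Since $F$ is a union of components of $QS^0$, the higher homotopy groups of the space of maps $BG \to BF$ can be read off from the stable cohomotopy of $BG$, which is known by the Segal conjecture \cite{Ca84,Fe87}. The set of components cannot be read off in this way, because $BF$ deloops the multiplication on $QS^0$ and not the addition. Our main result computes it.

\begin{theorem} \label{t:main}
Let $G$ be a compact Lie group.
\begin{enumerate}
\item The $J$-homomorphism $[BG,BO] \to [BG,BF]$ is surjective.
\item There is an isomorphism
\[
 \Dim : [BG,BF] \to \prod_p \cB_p(G),
\]
compatible with restriction to closed subgroups, which sends the spherical fibration of a virtual real representation $\alpha$ of dimension zero to the functions $H \mapsto \dim \alpha^H$.
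\item A stable spherical fibration over $BG$ is trivial if and only if it is trivial over $BC$ for every cyclic subgroup $C \leq G$ of prime power order.
\end{enumerate}
\end{theorem}

Here $\cB_p(G)$ is the group of conjugation invariant functions from the set of finite $p$-subgroups of $G$ to the $p$-adic integers $\bZ_p$ which vanish on the trivial subgroup and satisfy the Borel--Smith conditions. These are explicit linear relations and congruences, listed in Definition \ref{d:BS}.

For a finite group the answer is
\[
 [BG,BF] \cong \prod_p \bZ_p^{c_p},
\]
where $c_p$ is the number of conjugacy classes of non-trivial cyclic $p$-subgroups (Corollary \ref{c:finite}). For example, $[\bR P^\infty, BF] \cong \bZ_2$. In other words, every action of $C_2$ on $S^0$ has the form $S^{m(\sigma-1)}$ for a unique $2$-adic integer $m$, where $\sigma$ is the sign representation. For the circle we get $[\bC P^\infty,BF] \cong \prod_p \prod_{n \geq 0} \bZ_p$. For any $G$ the group $[BG,BF]$ is torsion free, and every characteristic class which vanishes on vector bundles vanishes on all stable spherical fibrations over $BG$.

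The case of the circle has the following consequence.

\begin{theorem} \label{t:cyc}
The Picard group of the category of cyclotomic spectra, in the sense of Nikolaus and Scholze \cite{NS18}, is $\bZ \times \prod_p \bZ_p^\times$. The element $(n,(u_p))$ corresponds to $S^n$ with the trivial circle action and with the Frobenius map at $p$ multiplied by $u_p$.
\end{theorem}

\subsection*{Outline}
Section \ref{s:dim} sets up notation and states Theorem \ref{t:main2}, which is the case of a finite $p$-group. In Section \ref{s:thom} we treat elementary abelian groups by finding all possible actions of the Steenrod algebra on a Thom class.

Section \ref{s:rec} contains the step from elementary abelian groups to general $p$-groups: an action which is trivial on every proper subgroup is inflated from the Frattini quotient. The difficulty is that a Borel action does not come with geometric fixed points, and we do not know in advance that its homotopy fixed points are connective. In Section \ref{s:picard} we combine the two previous sections to prove Theorem \ref{t:main2}.

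Section \ref{s:lie} passes to compact Lie groups by a transfer argument, and Section \ref{s:cyc} proves Theorem \ref{t:cyc}.

\subsection*{Relationship to other work}
The Picard group of \emph{genuine} $G$-spectra is well understood through the work of tom Dieck and Petrie \cite{tDP82}, Bauer \cite{Ba89}, Fausk, Lewis and May \cite{FLM01} and Krause \cite{Kr20}. Angeltveit \cite{An19} showed that an invertible $p$-complete genuine $C_{p^n}$-spectrum is determined by its dimension function. The Borel Picard group appears in \cite[Section 4]{Kr20}, where Krause points out that it is complicated and arranges his argument so that it need not be known. We are not aware of an earlier calculation of it in the literature.

For finite $G$, Grodal and Smith \cite{GS} have announced a classification by dimension functions of the fibrations over $BG$ whose fiber is a sphere of finite dimension; see also Okay and Yal\c{c}{\i}n \cite{OY18}. A stable fibration over $BG$ usually does not come from one of these, or from an invertible genuine $G$-spectrum. For instance, $S^{m(\sigma-1)}$ does neither when $m$ is not an integer. The question of when two representations give the same fibration is classical and goes back to Atiyah and Tall \cite{AT69}. What is new in Theorem \ref{t:main} is that it accounts for all fibrations.

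\section{Spherical fibrations and dimension functions} \label{s:dim}
Fiberwise smash product makes $BF$ the infinite loop space of a connective spectrum, and $J : BO \to BF$ is an infinite loop map \cite{Ma77}. This spectrum has finite homotopy groups, so it is the product of its $p$-localizations $h_p$. We put $\Sph_p(G) = h_p^0(BG)$, so that $[BG,BF] = \prod_p \Sph_p(G)$. Filtering $BG$ by finite skeleta exhibits $\Sph_p(G)$ as an inverse limit of finite abelian $p$-groups. Hence it is a compact $\bZ_p$-module, and group homomorphisms induce continuous $\bZ_p$-linear maps.

From now until the end of Section \ref{s:picard} we fix $p$ and drop it from the notation, and $G$ is a finite $p$-group unless we say otherwise. Let $\Pic(G)$ be the Picard group of $\Fun(BG,Sp^\wedge_p)$. Its elements are the $p$-complete spheres of any dimension with a Borel $G$-action. Such spheres and their smash products are always implicitly $p$-completed.

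The map $\Omega^\infty h_p \to BGL_1((S^0)^\wedge_p)$ is an isomorphism on $\pi_i$ for $i \geq 2$. On $\pi_1$ it is injective, with cokernel $\bZ_p^\times$ for $p$ odd and $\bZ_2^\times/\{\pm 1\}$ for $p=2$. There are no non-trivial homomorphisms from $G$ to this cokernel, so
\[
 \Pic(G) \cong \bZ \times \Sph(G).
\]
We therefore think of $X \in \Sph(G)$ as an action on the $p$-complete $S^0$.

A \emph{representation sphere} is an element $S^\alpha \in \Pic(G)$ with $\alpha \in RO(G)$. Let $RO_0(G)$ be the group of virtual representations of dimension zero. The map $\alpha \mapsto S^\alpha$ extends to a $\bZ_p$-linear map
\[
 j : RO_0(G) \otimes \bZ_p \to \Sph(G),
\]
and we continue to write $S^\alpha$ for $j(\alpha)$. We also extend the dimension function $\dim \alpha : H \mapsto \dim \alpha^H$ linearly.

\begin{defn} \label{d:BS}
Let $\Lambda$ be $\bZ$ or $\bZ_p$. A conjugation invariant function $f$ from the finite $p$-subgroups of a group to $\Lambda$ is a \emph{Borel--Smith function} if the following conditions hold for all finite $p$-subgroups $K \trianglelefteq H$.
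\begin{enumerate}
\item If $H/K \cong C_p \times C_p$, with subgroups $H_0/K, \ldots, H_p/K$ of order $p$, then $f(K)-f(H) = \sum_i (f(H_i)-f(H))$.
\item If $H/K \cong C_p$ and $p$ is odd, then $f(K)-f(H) \in 2\Lambda$.
\item If $H/K$ is $C_4$ or $Q_8$, with subgroup $H_0/K$ of order $2$, then $f(K)-f(H_0)$ lies in $2\Lambda$ or $4\Lambda$, respectively.
\end{enumerate}
\end{defn}

For a finite $p$-group, the $\bZ$-valued Borel--Smith functions are exactly the functions $\dim \alpha$ with $\alpha \in RO(G)$; see \cite{DH81} and \cite[Theorem III.5.4]{tD87}. They form the kernel of a map of finitely generated abelian groups, so we can tensor with $\bZ_p$ and conclude that
\begin{equation} \label{e:BS}
 \dim : RO_0(G) \otimes \bZ_p \to \cB_p(G) \quad \text{is surjective.}
\end{equation}
We also need two standard facts about characters.

\begin{lemma} \label{l:artin}
Let $G$ be any finite group.
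\begin{enumerate}
\item For $\alpha \in RO(G) \otimes \bZ_p$, the function $\dim \alpha$ is determined by its values on cyclic subgroups.
\item Every conjugation invariant function from the cyclic subgroups of $G$ to $\bZ$ has a positive multiple which is the restriction of $\dim \alpha$ for some $\alpha \in RO(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the character of $\alpha \in RO(G)$. By M\"obius inversion, the sum of $\chi$ over the generators of a cyclic group $C$ is $\sum_{D \leq C} \mu([C:D]) |D| \dim \alpha^D$. Summing over the cyclic subgroups $C$ of $H$ gives $|H| \dim \alpha^H$. This linear identity proves (1). The same formula shows that a rational valued character is determined by the values of $\dim \alpha$ on cyclic subgroups. The characters of the $\bR[G/C]$, one for each conjugacy class of cyclic subgroups, are rational valued and linearly independent. Now (2) follows by counting ranks.
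\end{proof}

Most of the work goes into the following result.

\begin{theorem} \label{t:main2}
Let $G$ be a finite $p$-group. Then $j : RO_0(G) \otimes \bZ_p \to \Sph(G)$ is surjective, and $S^\alpha$ is trivial if and only if $\dim \alpha = 0$.
\end{theorem}

Together with \eqref{e:BS}, this says that $\Dim(S^\alpha) = \dim \alpha$ defines an isomorphism $\Dim : \Sph(G) \to \cB_p(G)$, natural for injective group homomorphisms.

\section{The cohomology of the Thom spectrum} \label{s:thom}
Let $E$ be elementary abelian of rank $r \geq 1$. Cohomology has coefficients in $\bF_p$, and $\cA$ is the Steenrod algebra. Put $R = \bF_p[x_1,\ldots,x_r]$. Then $H^*(BE) = R$ for $p=2$, while for $p$ odd $H^*(BE)$ is the tensor product of $R$ with an exterior algebra on classes $u_1,\ldots,u_r$ with $\beta u_k = x_k$.

Choose one non-zero linear form $\ell \in R$ on each line. Let $\lambda_\ell$ be the one dimensional complex representation with Euler class $\ell$, or the real one if $p=2$. For a representation $\lambda$ we write $\bar\lambda = \lambda - \dim_{\bR} \lambda$. Recall that the Moore determinant $\det(x_k^{p^i})_{0 \leq i < r,\, 1 \leq k \leq r}$ is a non-zero scalar multiple of $\Delta = \prod_\ell \ell$.

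\begin{theorem} \label{t:elab}
The $\bZ_p$-module $\Sph(E)$ is free on the elements $S^{\bar\lambda_\ell}$.
\end{theorem}

For $X \in \Sph(E)$, the cohomology of the Thom spectrum $X_{hE}$ is a free $H^*(BE)$-module on a Thom class $U$ of degree zero, and the Cartan formula holds. Modules of this kind were studied under the name Thom modules in \cite{Ha85,BSS89}. Ours need not satisfy any instability condition. We first remove the exterior classes.

\begin{lemma} \label{l:odd}
Let $p$ be odd. Then $Q_i U = 0$ for every Milnor primitive $Q_i$, and $\cA \cdot U \subset R \cdot U$.
\end{lemma}

\begin{proof}
The $Q_i$ are anticommuting derivations of square zero, with $Q_i x_k = 0$ and $Q_i u_k = x_k^{p^i}$. Write $Q_i U = \tau_i U$, where $\tau_i \in H^*(BE)$ has odd degree. After inverting $\Delta$ we can find linear combinations $\nabla_1,\ldots,\nabla_r$ of $Q_0,\ldots,Q_{r-1}$, with coefficients in $R[1/\Delta]$, which act on $H^*(BE)[1/\Delta]$ as $\partial/\partial u_1, \ldots, \partial/\partial u_r$. Define $w$ by
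\[
 wU = \nabla_r \cdots \nabla_1 (u_1 \cdots u_r U).
\]
This element has degree zero. It is killed by each $\nabla_k$, and hence by $Q_0,\ldots,Q_{r-1}$. Sorting by the number of exterior factors gives $w = 1 + w_2 + w_4 + \cdots$.

Suppose $w \neq 1$, and let $w_n$ with $n \geq 2$ be the first non-zero term after $1$. For $i<r$ we have $\tau_i = -w^{-1} Q_i w$, and the part of this with $n-1$ exterior factors is $-Q_i w_n$. So $Q_i w_n \in H^*(BE)$.

We claim that the coefficients of $w_n$ have no pole along any $\ell$. After a change of basis we can assume that $\ell = x_1$. For $k \geq 2$, the product $\phi_k(z)$ of $z-v$ over all $v$ in the span of the $x_m$ with $m \neq k$ has the form $\sum_{i<r} a_i z^{p^i}$ with $a_i \in R$. The operator $\sum a_i Q_i$ acts on $H^*(BE)[1/\Delta]$ as $\phi_k(x_k) \, \partial/\partial u_k$, and $x_1$ does not divide $\phi_k(x_k)$. Hence $\partial w_n/\partial u_k$ has no pole along $x_1$ for $k \geq 2$. Every exterior monomial of length $n \geq 2$ contains some $u_k$ with $k \geq 2$, so the claim follows.

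Thus $w_n$ is an element of $H^0(BE)$ with at least two exterior factors, and is zero after all. So $w=1$, and $Q_i U = 0$ for $i<r$. It follows that the common kernel of $Q_0,\ldots,Q_{r-1}$ on $H^*(X_{hE})$ is $R \cdot U$. For $i \geq r$ the class $Q_i U$ lies in this kernel and has odd degree, so it vanishes too. Finally, the left ideal of $\cA$ generated by the $Q_i$ is two-sided. Hence every $Q_i$ kills $\cA \cdot U$, which gives $\cA \cdot U \subset R \cdot U$.
\end{proof}

Let $\cP$ be the quotient of $\cA$ by this ideal for $p$ odd, and let $\cP = \cA$ for $p=2$. We use Milnor's description \cite{Mi58} of its dual $\bF_p[\xi_1,\xi_2,\ldots]$ as the coordinate ring of the group of power series
\[
 g(z) = z + \xi_1 z^p + \xi_2 z^{p^2} + \cdots
\]
under composition, with coaction $x_k \mapsto g(x_k)$ on $R$. The $\cP$-module $R \cdot U$ is then described by a coaction $U \mapsto c(g;x) U$, where $c \in \bF_p[\xi_1,\xi_2,\ldots][[x_1,\ldots,x_r]]$. The series $c$ has constant term $1$, and the coefficient of $\prod \xi_i^{e_i}$ is a homogeneous polynomial of degree $\sum e_i(p^i-1)$ in the $x_k$. Coassociativity says that
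\begin{equation} \label{e:cocycle}
 c(g \circ h; x) = c(h;x) \, c(g; h(x)).
\end{equation}

Let $\cT$ be the group of all series with these properties, under multiplication. It is an abelian pro-$p$ group, and it is torsion free because Frobenius is injective on the power series ring. Sending $X$ to its series defines a continuous homomorphism $c : \Sph(E) \to \cT$, which takes $S^{\bar\lambda_\ell}$ to
\[
 c_\ell = g(\ell)/\ell = 1 + \sum_{i \geq 1} \xi_i \ell^{p^i-1}.
\]

\begin{prop} \label{p:cocycles}
The $\bZ_p$-module $\cT$ is free on the $c_\ell$.
\end{prop}

\begin{proof}
By Nakayama's lemma for compact modules it is enough to show that the $c_\ell$ form a basis of $\cT/\cT^p$. The argument is a form of Cartier descent. For $c \in \cT$, let $\theta_i(c) \in R$ be the coefficient of $\xi_i$. Each $\theta_i$ is a homomorphism, and $\theta_i(c_\ell) = \ell^{p^i-1}$. We will prove two statements:
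\begin{itemize}
\item[(a)] For each $c \in \cT$ there are unique $a_\ell \in \bF_p$ with $\theta_i(c) = \sum_\ell a_\ell \ell^{p^i-1}$ for all $i$.
\item[(b)] If $\theta_i(c) = 0$ for all $i$, then $c \in \cT^p$.
\end{itemize}
For $i \geq 1$ put $\partial_i = \sum_k x_k^{p^i} \partial/\partial x_k$. By Cramer's rule, $\Delta^p \, \partial/\partial x_k$ is an $R$-linear combination of $\partial_1,\ldots,\partial_r$.

To prove (a), give $R \cdot U$ the $\cP$-module structure defined by $c$. The element $D_i \in \cP$ dual to $\xi_i$ acts by $D_i(fU) = (\partial_i f + \theta_i f)U$. The $D_i$ commute and satisfy $D_i^p=0$, because the $\xi_i$ are primitive modulo $(\xi_1^p,\xi_2^p,\ldots)$. So for each $n \geq r$ there is a non-zero $f \in R$ such that $fU$ is killed by $D_1,\ldots,D_n$. This means that $\partial_i f = -\theta_i f$ for $i \leq n$.

Let $q$ be an irreducible factor of $f$ whose multiplicity is prime to $p$. Then $q$ divides $\partial_i q$ for $i \leq n$, so $q$ divides $\Delta^p \, \partial q/\partial x_k$ for every $k$. Since $q$ is not a $p$-th power, some $\partial q/\partial x_k$ is non-zero, and it has lower degree than $q$. Hence $q$ divides $\Delta$. So $f$ is a product of linear forms and a $p$-th power, and
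\[
 \theta_i = -\partial_i f/f = \sum_\ell a_\ell \ell^{p^i-1} \qquad \text{for } i \leq n
\]
with $a_\ell \in \bF_p$. There are only finitely many tuples $(a_\ell)$, so one of them works for arbitrarily large $n$.

For uniqueness, suppose $\sum a_\ell \ell^{p^i-1} = 0$ for all $i$, where $0 \leq a_\ell < p$. Then every $\partial_i$ kills $\prod \ell^{a_\ell}$, and therefore so does every $\partial/\partial x_k$. So this product is a $p$-th power, and all the $a_\ell$ are zero.

To prove (b), let $h(z) = z + \epsilon z^{p^i}$ with $\epsilon^2=0$. By assumption $c(h;x)=1$. We have $h \circ g = g + \epsilon g^{p^i}$, and \eqref{e:cocycle} gives $c(h \circ g;x) = c(g;x)$. Thus
\[
 \frac{\partial c}{\partial \xi_i} + \sum_{n \geq 1} \xi_n^{p^i} \frac{\partial c}{\partial \xi_{i+n}} = 0 \qquad \text{for all } i \geq 1.
\]
The part of $c$ of a given degree in $x$ involves only finitely many $\xi_i$, so descending induction gives $\partial c/\partial \xi_i = 0$ for all $i$. Next, $g \circ h = g + \epsilon z^{p^i}$, so \eqref{e:cocycle} gives $\partial_i c = \partial c/\partial \xi_i = 0$. Hence $\partial c/\partial x_k = 0$ for all $k$. It follows that $c$ is the $p$-th power of a series $c'$. This series has constant term $1$ and the required homogeneity, and it satisfies \eqref{e:cocycle} because Frobenius is injective.
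\end{proof}

\begin{proof}[Proof of Theorem \ref{t:elab}]
By Proposition \ref{p:cocycles} it remains to show that $c(X)=1$ implies that $X$ is trivial. In that case, using Lemma \ref{l:odd} when $p$ is odd, all Steenrod operations of positive degree kill $U$. So $H^*(X_{hE}) \cong H^*(BE)$ as an $\cA$-module. Adams, Gunawardena and Miller \cite[Theorem 1.6]{AGM85} proved that
\[
 \Ext_\cA^{s,t}(\bF_p, H^*(BE)) \cong \bigoplus_{K \leq E} \Ext_\cA^{s-r(K),\, t-r(K)}(H^*(B(E/K)), \bF_p),
\]
where $r(K)$ is the rank of $E/K$. In particular these groups vanish for $t<s$.

Let $S^0 = S_0 \leftarrow S_1 \leftarrow \cdots$ be an Adams resolution of finite type. The class $U$ gives a map $X_{hE} \to S^0/S_1$ which lifts to $S^0/S_2$. Given a map to $S^0/S_{s+1}$ with $s \geq 1$, the obstruction to lifting it to $S^0/S_{s+2}$ is a cocycle representing an element of $\Ext_\cA^{s+1,s}(\bF_p,H^*(X_{hE})) = 0$. So the map lifts after a change which does not affect its image in $S^0/S_s$. In the limit we get a map $X_{hE} \to (S^0)^\wedge_p$ which pulls the generator of $H^0$ back to $U$. Its adjoint is an equivariant map $X \to (S^0)^\wedge_p$ which is an isomorphism on cohomology, and hence an equivalence.
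\end{proof}

\section{Recognizing the trivial action} \label{s:rec}
In this section we also use genuine $G$-spectra, and these are not implicitly completed. We write $\map(-,-)$ for function spectra and $\Phi^K$ for geometric fixed points. We use the Segal conjecture \cite{Ca84} in the following form: if $G$ is a finite $p$-group and $D$ is a finite genuine $G$-spectrum, then $D \to \map(EG_+,D)$ is a mod $p$ equivalence of genuine $G$-spectra.

Let $Z \leq G$ be central of order $p$. The Tate construction $X \mapsto X^{tZ}$ is a lax symmetric monoidal functor from Borel $G$-spectra to Borel $G/Z$-spectra. If $X$ is bounded below, then $X^{tZ}$ is $p$-complete and depends only on $X^\wedge_p$. See \cite[Sections I.2 and I.3]{NS18}. We write $\infl$ for inflation along a quotient map.

\begin{lemma} \label{l:tate}
Let $Z \leq G$ be central of order $p$.
\begin{enumerate}
\item If $\alpha \in RO(G)$ then $(S^\alpha)^{tZ} \simeq S^{\alpha^Z}$.
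\item If $L \in \Pic(G/Z)$ then $(\infl L)^{tZ} \simeq L$.
\item If $X, Y \in \Pic(G)$ restrict to representation spheres on $Z$, then $X^{tZ}$ and $Y^{tZ}$ lie in $\Pic(G/Z)$, and $(X \sma Y)^{tZ} \simeq X^{tZ} \sma Y^{tZ}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case there is a natural $G/Z$-equivariant map from the right hand side to the left hand side. Being an equivalence and being invertible can both be checked on underlying spectra, so we can assume that $G=Z$. Then all the spectra involved are representation spheres. For these the Segal conjecture identifies $(-)^{tZ}$ with the $p$-completion of the monoidal functor $\Phi^Z$.
\end{proof}

The next lemma goes back to Carlsson's proof of the Segal conjecture \cite{Ca84}. A version with coefficients appears in \cite[Section 3]{Su26}.

\begin{lemma} \label{l:euler}
Let $W$ be a finite group and let $V$ be a complex representation of $W$ whose Euler class in $H^*(BW;\bF_p)$ is nilpotent. If $Y$ is a Borel $W$-spectrum and $Y/p$ is bounded below, then
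\[
 \holim_n \, (S^{-nV} \sma Y/p)_{hW} \simeq *.
\]
\end{lemma}

\begin{proof}
For each $n$ the functor $(S^{-nV} \sma -)_{hW}$ commutes with the limit of the Postnikov tower, for connectivity reasons. The homotopy groups of $Y/p$ are killed by $p^2$. So we can replace $Y/p$ by the Eilenberg--Mac\,Lane spectrum $HM$ of an $\bF_p[W]$-module $M$. The map $S^{-mV} \sma HM \to HM$ is obtained from $S^{-mV} \sma H\bF_p \to H\bF_p$ by smashing with $HM$ over $H\bF_p$. Under the Thom isomorphism the latter map is the $m$-th power of the Euler class, which is zero for large $m$. So all sufficiently long composites in the tower are null.
\end{proof}

Let $\Fr(G)$ denote the Frattini subgroup of $G$.

\begin{theorem} \label{t:rec}
Let $Z \leq \Fr(G)$ be a central subgroup of $G$ of order $p$. If $X \in \Sph(G)$ is trivial on every proper subgroup of $G$, then $X \simeq \infl(X^{tZ})$.
\end{theorem}

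We will lift a trivialization of $X^{tZ}$ to a trivialization of $X$, as Angeltveit does for genuine $C_{p^n}$-spectra in \cite[Section 4]{An19}. To get the connectivity which makes the lift possible, we use Carlsson's method of mapping out of an infinite representation sphere \cite{Ca84}.

\begin{proof}
Put $Q = G/Z$. By Lemma \ref{l:tate}, $L = X^{tZ}$ lies in $\Sph(Q)$ and is trivial on the proper subgroups of $Q$. If $H$ is a proper subgroup of $G$ then so is $HZ$, so $\infl L$ is trivial on $H$. We replace $X$ by $X \sma \infl L^{-1}$. By Lemma \ref{l:tate} again, we can then assume that $X^{tZ}$ is trivial, and we have to show that $X$ is trivial.

Let $V$ be the sum of all the complex characters of $G$ of order $p$. Then $Z$ acts trivially on $V$, $V^G=0$, and $V^H \neq 0$ for every proper subgroup $H$. Call a genuine $G$-spectrum $Y$ \emph{good} if
\[
 \map(S^{\infty V}, Y/p)^G \simeq *,
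\]
and use the same definition for genuine $Q$-spectra. If two terms of a cofiber sequence are good, then so is the third. Spectra of the form $\map(EG_+,Y)$ are good, because $S^{\infty V}$ is non-equivariantly contractible. Since the unit sphere $S(\infty V)$ has only proper isotropy groups, the cofiber sequence $S(\infty V)_+ \to S^0 \to S^{\infty V}$ gives the following.
\begin{itemize}
\item[$(*)$] A map of good spectra which is a mod $p$ equivalence on restriction to every proper subgroup is a mod $p$ equivalence on fixed points for the whole group.
\end{itemize}

Let $bX = \map(EG_+,X)$, regarded as a genuine $G$-spectrum. By our assumption and the Segal conjecture, its restriction to any proper subgroup $H$ is mod $p$ equivalent to the genuine sphere $S^0_H$. Let $\cF$ be the family of subgroups which do not contain $Z$, and consider the cofiber sequence
\[
 Y = E\cF_+ \sma bX \to bX \to \wt{E}\cF \sma bX.
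\]

We claim that $Y$ is good and that $Y^G/p$ is connective. Building up $\cF$ one conjugacy class at a time gives a finite filtration of $Y$, with one quotient $Y_K$ for each conjugacy class of subgroups $K \in \cF$. The geometric fixed points of $Y_K$ vanish away from the conjugates of $K$. So with $W = N_G(K)/K$ there is an equivalence
\[
 (D \sma Y_K)^G \simeq (\Phi^K D \sma \Phi^K bX)_{hW},
\]
natural in the genuine $G$-spectrum $D$; see \cite[Chapter V]{LMS86}. Since $K$ is proper, the underlying spectrum of $\Phi^K bX/p$ is $S^0/p$. Taking $D=S^0$ shows that $Y_K^G/p$ is connective. Taking $D = S^{-nV}$ gives
\[
 \map(S^{\infty V}, Y_K/p)^G \simeq \holim_n \, (S^{-nV^K} \sma \Phi^K bX/p)_{hW}.
\]
By Lemma \ref{l:euler}, the claim follows if the Euler class of the $W$-representation $V^K$ is nilpotent.

If $K$ is not normal in $G$, then $V^K$ contains the non-zero trivial summand $V^{N_G(K)}$, and its Euler class is zero. If $K$ is normal, then the Euler class is the product of the Bocksteins $\beta y$ of all the non-zero classes $y \in H^1(BW;\bF_p)$. The group $W=G/K$ is not elementary abelian, because $K$ does not contain $Z \leq \Fr(G)$. By Serre's theorem \cite{Se65}, for a $p$-group which is not elementary abelian some product of Bocksteins of non-zero classes of degree one is zero. So the Euler class is nilpotent, and the claim is proved.

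It follows that $\wt{E}\cF \sma bX$ is good. Since $Z$ acts trivially on $V$, the genuine $Q$-spectrum $B = (\wt{E}\cF \sma bX)^Z$ is good as well. The underlying Borel $Q$-spectrum of $B$ is $X^{tZ}$. On a proper subgroup $H/Z$, the spectrum $B$ is mod $p$ equivalent to $\Phi^Z S^0_H = S^0_{H/Z}$. So by the Segal conjecture, $(*)$ applies to $B \to \map(EQ_+,B)$. We conclude that the second map in
\[
 X^{hG} = (bX)^G \to B^Q \to (X^{tZ})^{hQ}
\]
is a mod $p$ equivalence. The composite is induced by the canonical map $X^{hZ} \to X^{tZ}$. Its fiber is $p$-complete and mod $p$ equivalent to $Y^G$, so it is connective. Hence the composite is surjective on $\pi_0$.

Choose a $Q$-equivariant equivalence $S^0 \to X^{tZ}$, and lift it to a $G$-equivariant map $f : S^0 \to X$. After trivializing $X$ on $Z$, the restriction of $f$ becomes an element $a + b[Z]$ of $\pi_0 (S^0)^{hZ}$, the $p$-completed Burnside ring of $Z$. Its image in $\pi_0 (S^0)^{tZ} = \bZ_p$ is $a$, so $a$ is a unit. Then the degree $a+pb$ of $f$ is a unit too, and $f$ is an equivalence.
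\end{proof}

\begin{cor} \label{c:frattini}
Let $E = G/\Fr(G)$. Inflation $\Sph(E) \to \Sph(G)$ is injective. If $X \in \Sph(G)$ is trivial on every proper subgroup of $G$, then $X$ is inflated from an element of $\Sph(E)$ which is trivial on every proper subgroup of $E$.
\end{cor}

\begin{proof}
If $\Fr(G)$ is non-trivial, then it contains a central subgroup $Z$ of $G$ of order $p$, and $\Fr(G/Z) = \Fr(G)/Z$. Now use Lemma \ref{l:tate}(2), Theorem \ref{t:rec} and induction on $|G|$.
\end{proof}

\section{The Picard group of $\Fun(BG,Sp^\wedge_p)$} \label{s:picard}
We now prove Theorem \ref{t:main2}, beginning with cyclic groups.

\begin{prop} \label{p:cyclic}
Theorem \ref{t:main2} holds for $G = C_{p^n}$.
\end{prop}

\begin{proof}
For $0 \leq i < n$, choose an irreducible real representation $\lambda_i$ with kernel $C_{p^i}$. The sphere $S^{\lambda_i}$ does not depend on this choice. Indeed, if $\lambda$ is a complex character and $k>0$ is prime to $p$, then $z \mapsto z^k$ is an equivariant map $S^\lambda \to S^{\lambda^{\otimes k}}$ of degree $k$. The functions $\dim \bar\lambda_i$ also do not depend on the choice, and they are linearly independent. So it is enough to show that $\Sph(G)$ is free on the $S^{\bar\lambda_i}$. For $n=1$ this is Theorem \ref{t:elab}.

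Let $n \geq 2$, and let $G' = C_{p^{n-1}} = \Fr(G)$, with representations $\lambda_i'$. The representation $\lambda_{n-1}$ is trivial on $G'$. For $i<n-1$ we can arrange that $\lambda_i$ restricts to $\lambda_i'$, with one exception: for $p=2$, the representation $\lambda_{n-2}$ restricts to twice the sign representation $\lambda'_{n-2}$.

Given $X \in \Sph(G)$, by induction its restriction to $G'$ is $S^{\sum m_i \bar\lambda_i'}$ with $m_i \in \bZ_p$. If $p=2$, the first Stiefel--Whitney class of this restriction is $m_{n-2}$ times the generator of $H^1(BG';\bF_2)$. Restriction from $G$ to $G'$ is zero on $H^1(-;\bF_2)$, so $m_{n-2}$ is even. For every $p$ we can therefore change $X$ by a combination of the $S^{\bar\lambda_i}$ so that it becomes trivial on $G'$. By Corollary \ref{c:frattini} it is then inflated from $G/G' \cong C_p$, so it is a $\bZ_p$-multiple of $S^{\bar\lambda_{n-1}}$.

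Finally, suppose $S^{\sum m_i \bar\lambda_i}$ is trivial. Restricting to $G'$ gives $m_i=0$ for $i<n-1$, and then $m_{n-1}=0$ because inflation is injective.
\end{proof}

\begin{prop} \label{p:detect}
If $X \in \Sph(G)$ is trivial on every cyclic subgroup of $G$, then $X$ is trivial.
\end{prop}

\begin{proof}
We can assume that $G$ is not cyclic, and by induction that $X$ is trivial on all proper subgroups. Then $E = G/\Fr(G)$ is not cyclic either. By Corollary \ref{c:frattini} and Theorem \ref{t:elab}, $X$ is inflated from some $S^\alpha$, with $\alpha = \sum m_\ell \bar\lambda_\ell$, which is trivial on the cyclic subgroups of $E$. Proposition \ref{p:cyclic} and Lemma \ref{l:artin}(1) give $\dim \alpha = 0$. If $H$ is the kernel of $\lambda_\ell$, then $\dim \alpha^H - \dim \alpha^E = m_\ell \dim_{\bR} \lambda_\ell$. Hence $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
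The description of the kernel of $j$ follows from Propositions \ref{p:cyclic} and \ref{p:detect} and Lemma \ref{l:artin}(1). We prove surjectivity by induction on $|G|$. By Theorem \ref{t:elab} and Proposition \ref{p:cyclic}, we can assume that $G$ is neither elementary abelian nor cyclic.

Let $\cC$ be the group of conjugation invariant functions from the cyclic subgroups of $G$ to $\bZ$ which vanish on the trivial subgroup. For $X \in \Sph(G)$ and $C \leq G$ cyclic, Proposition \ref{p:cyclic} lets us define $f_X(C) = \Dim(X|_C)(C)$. Inner automorphisms act trivially on $\Sph(G)$, so $f_X \in \cC \otimes \bZ_p$. By Proposition \ref{p:detect}, the function $f_X$ determines $X$.

By Lemma \ref{l:artin}(2), the functions $f_{S^\alpha}$ with $\alpha \in RO_0(G) \otimes \bZ_p$ form an open subgroup of $\cC \otimes \bZ_p$. The subgroup $\cC$ is dense, and so is $2\cC$ if $p$ is odd. After changing $X$ by an element of the image of $j$, we can thus assume that $f_X$ takes integer values, and even values if $p$ is odd. Then $X$ restricts to a representation sphere on every subgroup of order $p$. By Lemma \ref{l:artin}(2) there are $N \geq 1$ and $\alpha \in RO_0(G)$ with $X^{\sma N} \simeq S^\alpha$. Put
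\[
 f = \tfrac{1}{N} \dim \alpha.
\]
This is a rational valued function on all subgroups of $G$, and it extends $f_X$. It is enough to show that $f \in \cB_p(G)$. For then \eqref{e:BS} gives $f = \dim \gamma$ with $\gamma \in RO_0(G) \otimes \bZ_p$, and $X \simeq S^\gamma$.

If $H$ is a proper subgroup, then $X|_H \simeq S^\delta$ for some $\delta \in RO_0(H) \otimes \bZ_p$ by induction. The description of the kernel of $j$ gives $N \dim \delta = \dim \alpha|_H$. So $f$ restricts to a $\bZ_p$-valued Borel--Smith function on $H$.

If $Z \leq G$ is central of order $p$, then Lemma \ref{l:tate} shows that $X^{tZ} \in \Pic(G/Z)$ and $(X^{tZ})^{\sma N} \simeq S^{\alpha^Z}$. By induction $X^{tZ} \simeq S^n \sma S^\delta$ with $n \in \bZ$ and $\delta \in RO_0(G/Z) \otimes \bZ_p$, and then $N(n + \dim \delta) = \dim \alpha^Z$. So $H/Z \mapsto f(H)$ is a $\bZ_p$-valued Borel--Smith function on $G/Z$. In particular $f(G) \in \bZ_p$.

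Every non-trivial normal subgroup of $G$ contains such a $Z$. We have therefore verified the conditions in Definition \ref{d:BS} for all $K \trianglelefteq H$, except when $K$ is trivial and $H=G$. Since $G$ is neither cyclic nor elementary abelian, this leaves only $G=Q_8$, where we need $f(Z) \equiv 0 \bmod 4$ for the center $Z$. Here $X|_Z \simeq S^{m(\sigma-1)}$ with $m = -f(Z)$, and this has total Stiefel--Whitney class $(1+x)^m$. Every class in $H^1(BQ_8;\bF_2)$ restricts to zero on $Z$, and $H^2(BQ_8;\bF_2)$ is spanned by products of such classes. So $m$ and $\binom{m}{2}$ are both even, and $4$ divides $m$.
\end{proof}

\section{Proof of Theorem \ref{t:main}} \label{s:lie}
Let $G$ be a compact Lie group and fix a prime $p$. For $X \in \Sph_p(G)$ and a finite $p$-subgroup $H$, define $\Dim(X)(H) = \Dim(X|_H)(H)$. Since inner automorphisms act trivially on $\Sph_p(G)$, this gives a homomorphism $\Dim : \Sph_p(G) \to \cB_p(G)$. It is compatible with restriction and has the stated value on representations.

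We reduce to finite $p$-groups in the same way as Feshbach \cite{Fe87}. Let $T$ be a maximal torus, and let $P \leq N_G(T)$ be the preimage of a Sylow $p$-subgroup of $N_G(T)/T$. Then $\chi(G/P) = [N_G(T):P]$ is prime to $p$.

Let $T_\infty$ be the $p$-power torsion subgroup of $T$. The group $T/T_\infty$ is uniquely $p$-divisible, so finite $p$-groups have no higher cohomology with these coefficients. Hence $P/T_\infty \to P/T$ has a splitting, and every finite $p$-subgroup of $P/T_\infty$ is conjugate into its image. The preimage $P_\infty \leq P$ of this image is a union of finite $p$-groups $P_1 \leq P_2 \leq \cdots$, and every finite $p$-subgroup of $P$ is conjugate into some $P_n$. Give $T_\infty$ and $P_\infty$ the discrete topology. Since $BT_\infty \to BT$ is a mod $p$ homology equivalence, so is $BP_\infty \to BP$.

Let $k_p$ be the $p$-completion of the connective spectrum with infinite loop space $BO$, so that $J$ gives a map $k_p \to h_p$. Let $e$ be either $k_p$ or $h_p$. The groups $e^*(BP_n)$ are compact, so there is no $\lim^1$ term and
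\begin{equation} \label{e:lim}
 e^0(BP) \cong \lim_n e^0(BP_n).
\end{equation}
Let $\tr : e^0(BP) \to e^0(BG)$ be the Becker--Gottlieb transfer \cite{BG75}. Then $\tr(X|_P) = u X$, where $u = \tr(1) \in \pi^0(BG_+)$. The augmentation of $u$ is $\chi(G/P)$, so $u$ acts invertibly on $e^0(BG)$, and also on $e^0(BH)$ for every closed subgroup $H$.

\begin{proof}[Proof of parts \textnormal{(2)} and \textnormal{(3)}]
We have just seen that $\Sph_p(G) \to \prod_n \Sph_p(P_n)$ is injective. So (3) follows from Proposition \ref{p:detect}, and $\Dim$ is injective by Theorem \ref{t:main2}.

Let $f \in \cB_p(G)$. For each finite $p$-subgroup $H$ there is a unique $X_H \in \Sph_p(H)$ with $\Dim(X_H) = f|_H$. By \eqref{e:lim} the $X_{P_n}$ determine an element $X_P \in \Sph_p(P)$, and its dimension function agrees with $f$ on all finite $p$-subgroups of $P$.

Now let $H \leq G$ be a finite $p$-subgroup, and choose a finite $H$-CW structure on $G/P$, with cells $H/H_s \times D^{d_s}$. The double coset formula (\cite{Fe79}, \cite[Chapter IV]{LMS86}) says that in any cohomology theory
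\[
 \tr(y)|_H = \sum_s (-1)^{d_s} \tr_{H_s}^H (\kappa_s^* y),
\]
where each $\kappa_s : H_s \to P$ is given by conjugation by an element of $G$. Since $f$ is conjugation invariant, $\kappa_s^* X_P$ and $X_H|_{H_s}$ have the same dimension function, so they are equal. Applying the formula to $y=X_P$ and to $y = 1 \in \pi^0(BP_+)$ gives
\[
 \tr(X_P)|_H = \sum_s (-1)^{d_s} \tr_{H_s}^H(1) \cdot X_H = u|_H \cdot X_H.
\]
So $u^{-1} \tr(X_P)$ restricts to $X_H$ for every $H$, and its dimension function is $f$.
\end{proof}

\begin{proof}[Proof of part \textnormal{(1)}]
The image of $k_p^0(BP_n) \to h_p^0(BP_n)$ is a $\bZ_p$-submodule containing the image of $RO_0(P_n)$, so this map is surjective by Theorem \ref{t:main2}. By compactness and \eqref{e:lim} the same holds for $BP$. The formula $X = u^{-1}\tr(X|_P)$ then shows that $k_p^0(BG) \to h_p^0(BG)$ is surjective.

It remains to pass from $p$-complete to integral classes. Let $B_n$, $n \geq 1$, be the skeleta of a CW model of $BG$ of finite type, and let $A_n = [B_n,BO]$. Fix $X \in [BG,BF]$. The group $[B_n,BF]$ is finite and $k_p^0(B_n) = A_n \otimes \bZ_p$. So by the previous paragraph, every primary component of $X|_{B_n}$ lies in $J(A_n)$. Hence $X|_{B_n} \in J(A_n)$.

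By the Atiyah--Segal completion theorem for real $K$-theory \cite[Section 7]{AS69}, the tower $(A_n)$ satisfies the Mittag-Leffler condition. Let $A_n' \subset A_n$ be the image of $A_m$ for $m \gg n$, so the maps in the tower $(A_n')$ are surjective. The set
\[
 L_n = \{ a \in A_n' \mid J(a) = X|_{B_n} \}
\]
is non-empty, and it is a coset of $K_n = \ker(J|_{A_n'})$.

Fix $n$, and for $m \geq n$ let $M_m$ be the cokernel of $K_m \to A_n'$. This is a quotient of the finite group $J(A_m')$. The Adams conjecture, for which see \cite{BG75}, says that $J((\psi^k-1)a)$ is killed by a power of $k$. So if $k \in \{2,3\}$ is prime to $p$, the $p$-primary part of $M_m$ is a quotient of $A_n'/(\psi^k-1)A_n'$. These two groups are finite, because $\psi^k$ acts on $A_n \otimes \bQ \cong \bigoplus_{i>0} H^{4i}(B_n;\bQ)$ with eigenvalues $k^{2i} \neq 1$. Thus the order of $M_m$ is bounded independently of $m$.

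It follows that the images of the $K_m$ in $K_n$ stabilize, and hence so do the images of the $L_m$ in $L_n$. So $\lim L_n$ is non-empty. An element of it is realized by some $a \in [BG,BO]$, and $J(a) = X$ because $[BG,BF] = \lim [B_n,BF]$.
\end{proof}

\begin{cor} \label{c:finite}
If $G$ is finite, then $\Sph_p(G) \cong \bZ_p^{c_p}$, where $c_p$ is the number of conjugacy classes of non-trivial cyclic $p$-subgroups of $G$.
\end{cor}

\begin{proof}
By Theorem \ref{t:main}, evaluating $\Dim$ on these subgroups embeds $\Sph_p(G)$ in $\bZ_p^{c_p}$. By Lemma \ref{l:artin}(2) the image has finite index.
\end{proof}

\section{Proof of Theorem \ref{t:cyc}} \label{s:cyc}
Recall from \cite{NS18} that a cyclotomic spectrum is a spectrum $X$ with a Borel $S^1$-action and, for each prime $p$, a map $\varphi_p : X \to X^{tC_p}$ which is equivariant with respect to $S^1 \cong S^1/C_p$. The smash product is formed on underlying spectra, using the lax monoidal structure of the Tate construction. The unit is $S^0$ with the trivial action and the canonical maps $S^0 \to (S^0)^{tC_p} \simeq (S^0)^\wedge_p$. In this section spheres are not implicitly completed.

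\begin{proof}[Proof of Theorem \ref{t:cyc}]
Let $X$ be an invertible cyclotomic spectrum with inverse $Y$. After a shift we can assume that both have underlying spectrum $S^0$. Fix $p$, and let $v \in \pi_0 X^{tC_p}$ and $v' \in \pi_0 Y^{tC_p}$ be the images of generators under $\varphi_p$. Then $vv' = \pm 1$ in $\pi_0 (S^0)^{tC_p}$.

We first show that $X^\wedge_p$ is trivial on $C_p$. Since $vv'=\pm1$, the image of $v$ in $\pi_0 (H\bF_p \sma X)^{tC_p}$ is non-zero. It is killed by all Steenrod operations of positive degree, acting through $H\bF_p$, because it comes from the unit $S^0 \to H\bF_p$. The map
\[
 H^*(Y_{hC_p};\bF_p) = \pi_{-*} (H\bF_p \sma X)^{hC_p} \to \pi_{-*} (H\bF_p \sma X)^{tC_p}
\]
commutes with Steenrod operations. By the Thom isomorphism it is injective, and bijective in degree zero. So all operations of positive degree kill the Thom class of $Y_{hC_p}$. By Theorem \ref{t:elab} and Proposition \ref{p:cocycles}, $Y^\wedge_p$ is trivial on $C_p$, and hence so is $X^\wedge_p$.

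By Lemma \ref{l:tate}, the spectra $X^{tC_p}$ and $Y^{tC_p}$ are then $p$-complete $0$-spheres, and $vv' = \pm 1$ shows that $v$ is a generator. So $\varphi_p$ induces an equivalence $X^\wedge_p \simeq X^{tC_p}$. Suppose that $X^\wedge_p$ is trivial on $C_{p^n}$ for some $n \geq 1$. Then $X^{tC_p}$ is trivial on $C_{p^{n+1}}/C_p$, and Theorem \ref{t:rec} shows that $X^\wedge_p$ is trivial on $C_{p^{n+1}}$. By induction and Theorem \ref{t:main}(3), the $S^1$-action on $X$ is trivial.

The Frobenius map is now an element of $\pi_0 ((S^0)^\wedge_p)^{hS^1}$. As in \eqref{e:lim}, and by the Segal conjecture, this group is the inverse limit of the $p$-completed Burnside rings of the $C_{p^n}$. Restriction sends $[C_{p^{n+1}}/C_{p^i}]$ to $p[C_{p^n}/C_{p^i}]$ for $i \leq n$, so it is divisible by $p$ on augmentation ideals. The limit is therefore $\bZ_p$, detected by the degree.

So $X$ is determined by the degrees $u_p \in \bZ_p^\times$ of its Frobenius maps. These do not depend on the trivialization, since the same calculation shows that an equivariant automorphism of $S^0$ becomes $\pm 1$ after $p$-completion. Conversely, every sequence $(u_p)$ of units defines a cyclotomic structure on $S^0$. Smash product multiplies these sequences, so all the resulting objects are invertible.
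\end{proof}

\end{document}
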